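\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[plain]{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Irreducible factors of Fekete polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fekete polynomial of a prime $p$ has the Legendre symbols modulo $p$ as its coefficients. Min\'a\v{c}, Nguyen and T\^an conjectured that it is irreducible once its roots at $0$ and $\pm1$ are removed. We prove unconditionally that, for every large $p$, it has an irreducible factor of degree at least
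\[
(1-10^{-400})\,p,
\]
and that the conjecture holds for $p$ unless the remaining factor has Mahler measure in $(1,1+10^{-400})$. We also prove unconditionally that all but $O((\log p)^{10})$ of its $p$ cyclic shifts are irreducible apart from cyclotomic factors.
\end{abstract}

\maketitle

\section{Introduction}
Let $p$ be an odd prime, let $\chi$ be the Legendre symbol modulo $p$, and let $F(X)=\sum_{a=1}^{p-1}\chi(a)X^a$ be the Fekete polynomial. Thus $F/X$ is a Littlewood polynomial of degree $p-2$. Put
\[
f\coloneqq\frac{F}{X(1-X)}\quad\text{if }p\equiv3 \!\!\pmod 4,\qquad
f\coloneqq\frac{F}{X(1-X)^2(1+X)}\quad\text{if }p\equiv1 \!\!\pmod 4.
\]
Then $f\in\Z[X]$ is monic, $f(0)=1$, and $f(\pm1)\neq0$ \cite[Lemma~4]{CGPS}. Min\'a\v{c}, Nguyen and T\^an \cite[Remark~4.15]{MNT} conjectured that $f$ is always irreducible, and checked this for $p<10^4$.

Much is now known when the coefficients are random. For independent coefficients there are the theorems of Breuillard and Varj\'u \cite{BV} under GRH, the unconditional theorems of \cite{BKK,BHKP}, and Kogler's proof of the Odlyzko--Poonen conjecture \cite{Kogler}. Random multiplicative coefficients, a model for $\chi$, were treated by Varj\'u and Xu \cite{VX} under GRH and by Klurman and Matei \cite{KM} in special degrees. These results allow an exceptional set, so they say nothing about $f$ itself. The aim of this paper is to treat every large prime:

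\begin{theorem}\label{thm:short}
For every sufficiently large prime $p$, the polynomial $f$ has an irreducible factor of degree at least $(1-10^{-400})p$. If Lehmer's conjecture holds, then $f$ is irreducible for every sufficiently large $p$.
\end{theorem}

Here Lehmer's conjecture \cite{Lehmer} is the statement that the Mahler measure $M(q)=\prod_{q(\alpha)=0}\max(1,|\alpha|)$ of a monic $q\in\Z[X]$ is either $1$ or at least $1.176\ldots$. We need only a tiny part of this gap, since Theorem~\ref{thm:short} is a consequence of the following unconditional result.

\begin{theorem}\label{thm:main}
For every sufficiently large prime $p$ we have $f=gh$, where $g,h\in\Z[X]$ are monic, $g$ is irreducible, and
\begin{equation}\label{eq:main}
\deg h<10^{-405}p,\qquad M(h)<1+10^{-405}.
\end{equation}
Every irreducible factor of $h$ has Mahler measure greater than $1$ and degree $\gg p/(\log p)^4$.
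\end{theorem}

The cyclic shifts $F_t(X)\coloneqq\sum_{a=0}^{p-1}\chi(a+t)X^a$ of $F=F_0$ are called Turyn polynomials; see \cite{Mossinghoff}, and \cite{KM} for an earlier application of irreducibility results to polynomials of this type. For nearly all shifts we need no hypothesis.

\begin{theorem}\label{thm:shifts}
Let $p$ be sufficiently large and let $2\leq t\leq p-1$. Suppose that
\begin{equation}\label{eq:gcd}
\gcd(t-1,p-1)+\gcd(t,p+1)\leq p/(\log p)^5.
\end{equation}
Then $F_t$ is the product of one irreducible polynomial and of cyclotomic polynomials whose total degree is at most the left side of \eqref{eq:gcd}. Only $O((\log p)^{10})$ values of $t$ violate \eqref{eq:gcd}.
\end{theorem}

\begin{remark}
We do not prove the conjecture of \cite{MNT} unconditionally, and an unspecified gap in Lehmer's problem would not suffice. The constant in \eqref{eq:main} can be lowered, but our method does not make it tend to $0$.
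\end{remark}

\begin{remark}
For primes of a special form, Theorem~\ref{thm:main} does give irreducibility outright. If $p=2\ell+1$ with $\ell$ an odd prime, then $f\equiv\Phi_\ell^2\pmod 2$, where $\Phi_\ell$ is the $\ell$th cyclotomic polynomial. Hence $f$ is irreducible if $p$ is large and the order of $2$ modulo $\ell$ is at least $10^{-400}p$.
\end{remark}

The proof of Theorem~\ref{thm:main} combines the places $p$, $2$ and $\infty$. As in \cite{BHKP}, a Newton polygon provides the factor $g$, but here it shows only that $\deg g\geq p/2-O(\sqrt p)$. The point is that $g$ absorbs almost all of the resultant of $f$ and $X^p-1$. So if $\alpha$ is a root of $h$, then $u=1/(\alpha^p-1)$ is nearly an algebraic integer, and it satisfies $(\alpha-1)u\equiv1\pmod 2$. On the other hand, for all but a minute proportion of the complex roots of $f$, the number $u$ lies in a set of capacity less than $2$. These facts are incompatible unless $h$ has very few roots.

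Throughout, $p$ is sufficiently large and roots are counted with multiplicity. We write $e(x)\coloneqq e^{2\pi ix}$, $\zeta\coloneqq e(1/p)$ and $\gamma\coloneqq F(\zeta)$. By the theory of Gauss sums, $\gamma^2=\pm p$ and
\begin{equation}\label{eq:gauss}
F_t(\zeta^k)=\chi(k)\zeta^{-kt}\gamma\qquad(k\in\Z).
\end{equation}

\section{Proof of Theorem~\ref{thm:shifts}}

We begin with a lemma that applies to every shift, including $t=0$.

\begin{lemma}\label{lem:small}
Let $q\neq X$ be a monic irreducible factor of $F_t$ that is not cyclotomic. Then $\deg q\gg p/(\log p)^4$.
\end{lemma}

\begin{proof}
By \eqref{eq:gauss}, there is a $Q\in\Z[X]$ of degree less than $p$ with
\[
X^{p-1}F_t(X)F_t(1/X)-pX^{p-1}=\Phi_p(X)Q(X).
\]
Multiplying by $X-1$, we see that the absolute values of the coefficients of $Q$ have sum at most $p^2$. Let $\alpha$ be a root of $q$. Then $\Phi_p(\alpha)Q(\alpha)=-p\alpha^{p-1}$, so $Q(\alpha)\neq0$. We claim that
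\[
|Q(\alpha)|\leq4p^2\min(1,|\alpha|)^{p-1}.
\]
If $1/2<|\alpha|^p<2$, this follows from the bound on the coefficients. Otherwise $|\alpha^p-1|\geq\frac12\max(1,|\alpha|)^p$, and it follows from $Q(\alpha)=-p\alpha^{p-1}(\alpha-1)/(\alpha^p-1)$.

Now take the product over the roots of $q$. Since $q(0)=\pm1$, we obtain $M(q)^{p-1}\leq(4p^2)^{\deg q}$. Dobrowolski's theorem \cite{Dob} implies $\log M(q)\gg(\log p)^{-3}$, and the lemma follows.
\end{proof}

For a polynomial $A$, put $A^*\coloneqq X^{\deg A}A(1/X)$. The next proof uses Ljunggren's device \cite{Ljunggren} of comparing $AB$ with $AB^*$, which is also the starting point of \cite{Kogler}.

\begin{proof}[Proof of Theorem~\ref{thm:shifts}]
If \eqref{eq:gcd} fails, then $(t-1)/(p-1)$ or $t/(p+1)$ has reduced denominator $O((\log p)^5)$. This proves the last assertion. From now on assume \eqref{eq:gcd}.

The polynomial $F_t$ has degree $p-1$, its extreme coefficients are $\pm1$, and $F_t^*=\chi(-1)F_{p+1-t}$. Put $b=p-t$ and $b'=t-1$. Then $b\neq b'$ by \eqref{eq:gcd}, and
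\begin{equation}\label{eq:mod2}
F_t\equiv\Phi_p+X^b,\qquad F_t^*\equiv\Phi_p+X^{b'}\pmod 2.
\end{equation}
Let $\Delta\in\Z[X]$ be the monic greatest common divisor of $F_t$ and $F_t^*$. In $\FF_2[X]/(\Delta)$, the element $X$ is a unit and $X^b=X^{b'}$. Hence $X^p=X^{2b+1}$ in this ring, and
\[
0=(X+1)F_t=(X^b+1)(X^{b+1}+1).
\]
As $\Delta$ also divides $X^{|b-b'|}+1$ modulo $2$, we get
\[
\deg\Delta\leq\gcd(b,b')+\gcd(b+1,b'+1)=\gcd(t-1,p-1)+\gcd(t,p+1).
\]
By Lemma~\ref{lem:small}, $\Delta$ is a product of cyclotomic polynomials. Conversely, the cyclotomic part of $F_t$ divides $\Delta$. It remains to show that $F_t$ cannot be written as $AB$, with $A,B\in\Z[X]$ both having a noncyclotomic factor.

Suppose that it can, and put $W=AB^*$. Then $WW^*=F_tF_t^*$, so $W(1)=0$ and $W(\zeta)\overline{W(\zeta)}=p$. Only one prime of $\Z[\zeta]$ lies above $p$. Therefore $W(\zeta)/\gamma$ is a unit whose conjugates all have modulus $1$, and so it equals $\pm\zeta^{-s}$ for some $0\leq s<p$. By \eqref{eq:gauss}, the polynomials $W$ and $\pm F_s$ agree at all $p$th roots of unity, so they are equal. We have $s\geq2$, since $\deg W=p-1$ and $W(0)\neq0$. By \eqref{eq:mod2},
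\[
F_tF_t^*\equiv\Phi_p^2+X^{p-1}+\Phi_p\cdot(X^{p-t}+X^{t-1})\pmod 2,
\]
and comparison with the same formula for $s$ gives $s\in\{t,p+1-t\}$. Thus $W=\pm F_t$ or $W=\pm F_t^*$, which means that $B=\pm B^*$ or $A=\pm A^*$. Then $A$ or $B$ divides $\Delta$, a contradiction.
\end{proof}

\section{Bernoulli numbers and divisors over \texorpdfstring{$\Q_p$}{Qp}}

Put $m\coloneqq(p-1)/2$. Modulo $p$, the polynomial $F$ vanishes to order $m$ at $1$ \cite[\S5]{MNT}. We show that a single irreducible factor accounts for almost all of this vanishing. To do so for every $p$, we must exclude long runs of Bernoulli numbers $B_n$ divisible by $p$. The argument is in the style of Stepanov's method.

\begin{lemma}\label{lem:bernoulli}
Let $K=\lceil\sqrt p\,\rceil$ and $n=m+2K-1$. Then $B_{m+1},\ldots,B_n$ are not all divisible by $p$.
\end{lemma}

\begin{proof}
Suppose that they are. Since $n\leq p-2$, the numbers $B_0,\ldots,B_n$ lie in $\Z_{(p)}$. Let
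\[
y=\frac1{e^T-1}=\sum_{r\geq0}B_r\frac{T^{r-1}}{r!},
\]
and write $[T^r]$ for the coefficient of $T^r$. We have $y^{k+1}=-y^k-(y^k)'/k$. So for $1\leq k\leq K$, the series $y^k$ is a $\Z_{(p)}$-linear combination of $y,y',\ldots,y^{(k-1)}$. Consequently
\[
[T^r]\,y^k\equiv0\pmod p\qquad\text{if }r\geq m\text{ and }r+k\leq n.
\]
For $0\leq l<K$, the series $e^{lT}y^K=(1+y)^ly^{K-l}$ is an integer combination of $y,\ldots,y^K$. Hence
\begin{equation}\label{eq:vanish}
[T^{n-K-i}]\,e^{lT}y^K\equiv0\pmod p\qquad(0\leq i,l<K).
\end{equation}
Now consider $P(Z)\coloneqq[T^n]\,e^{ZT}(Ty)^K\in\Z_{(p)}[Z]$. It has degree $n$ and leading coefficient $1/n!$, and the left side of \eqref{eq:vanish} is $P^{(i)}(l)$. So $P\bmod p$ has $K$ distinct roots of multiplicity at least $K$. This is impossible, as $K^2\geq p>n$.
\end{proof}

\begin{lemma}\label{lem:padic}
We have $f=gh$, where $g,h\in\Z[X]$ are monic, $g$ is irreducible, and the nonzero integer $\prod_{h(\alpha)=0}(\alpha^p-1)$ has absolute value at most $p^{2\sqrt p+4}$.
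\end{lemma}

\begin{proof}
Write $F(1+Y)=\sum_jc_jY^j$ and $s_j=\sum_{a=1}^{p-1}\chi(a)a^j$. Then $j!\,c_j-s_j$ is an integer combination of $s_0,\ldots,s_{j-1}$. Since $\chi(a)\equiv a^m\pmod p$, we find that $p\mid c_j$ for $j<m$ and $p\nmid c_m$.

Let $j_0$ be the least index with $p^2\nmid c_{j_0}$. It is also the least index with $p^2\nmid s_{j_0}$. We claim that $j_0\leq2\lceil\sqrt p\,\rceil-1$. Let $1\leq j<m$ with $m+j$ even, and put $k=pm+j$. Then $k\equiv m+j\not\equiv0\pmod{p-1}$ and $\chi(a)\equiv a^{pm}\pmod{p^2}$. The standard congruence for power sums and Kummer's congruence \cite[\S15.2]{IR} give
\[
s_j\equiv\sum_{a=1}^{p-1}a^k\equiv pB_k\equiv pj\,\frac{B_{m+j}}{m+j}\pmod{p^2}.
\]
Since $B_{m+j}=0$ when $m+j$ is odd, the claim follows from Lemma~\ref{lem:bernoulli}.

As $j_0<m/2$, the $p$-adic Newton polygon of $F(1+Y)$ has an edge from $(j_0,1)$ to $(m,0)$. This edge gives an irreducible factor of $F$ over $\Q_p$ of degree $m-j_0$. Let $g$ be the monic irreducible factor of $f$ over $\Q$ that it divides, and let $h=f/g$.

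Let $v$ be the valuation of $\overline{\Q}_p$ with $v(p)=1$. At most $j_0$ roots $\alpha$ of $h$ have $v(\alpha-1)>0$. By the Newton polygon, each of these has $v(\alpha-1)\geq1/m>v(\zeta-1)$, and hence $v(\Phi_p(\alpha))=1$. The other roots have $v(\Phi_p(\alpha))=0$. The integer $\prod_{h(\alpha)=0}\Phi_p(\alpha)=\prod_{k=1}^{p-1}h(\zeta^k)$ divides $\prod_{k=1}^{p-1}F(\zeta^k)=\pm p^m$, so its absolute value is at most $p^{j_0}$. Finally, $0<|h(1)|\leq|f(1)|\leq p^3$.
\end{proof}

\section{Equidistribution and complex roots}

In this section we locate the complex roots of $f$ relative to the $p$th roots of unity. The description of $F$ by a random series goes back to Conrey, Granville, Poonen and Soundararajan \cite{CGPS}; see also \cite{KLM}. Define
\[
S_k\coloneqq\sum_{j\neq0}\frac{\chi(k+j)}{j},\qquad G_k(x)\coloneqq\sum_{j\in\Z}\frac{\chi(k+j)}{x-j},
\]
where the series are summed symmetrically. Then
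\begin{equation}\label{eq:G}
G_k(x)=\frac{\chi(k)}x-S_k-\sum_{j\neq0}\frac{\chi(k+j)\,x}{j(j-x)},
\end{equation}
and the last series converges absolutely. By \eqref{eq:gauss}, we have $F(X)/(X^p-1)=(\gamma/p)\sum_{a=1}^{p-1}\chi(a)\zeta^a/(X-\zeta^a)$. Inserting the partial fraction expansion of the cotangent gives
\begin{equation}\label{eq:interp}
F\Big(e\Big(\frac{k+x}p\Big)\Big)=\frac{\gamma}{2\pi i}\,(e(x)-1)\,G_k(x).
\end{equation}

Every complex root $\alpha$ of $f$ has a unique expression
\[
\alpha=e\Big(\frac{k+x}p\Big),\qquad 0\leq k<p,\quad -\tfrac12<\Re x\leq\tfrac12.
\]
Here $x\neq0$ and $G_k(x)=0$. We keep this notation, and put
\[
u\coloneqq\frac1{\alpha^p-1}=-\frac12-\frac i2\cot\pi x.
\]

\begin{lemma}\label{lem:cyclotomic}
The polynomial $f$ has no cyclotomic factor.
\end{lemma}

\begin{proof}
Suppose that $\Phi_d\mid f$. Then $d\geq3$, and $p\nmid d$ because $\deg f<p-1$. For each $a$ coprime to $d$ we have $G_0(pa/d)=0$, that is, $\sum\chi(r)/r=0$, where $r$ runs over the integers congruent to $-pa$ modulo $d$. Since $d\geq3$, there is a Dirichlet character $\psi$ modulo $d$ such that $\chi\psi$ is odd. Multiplying by $\psi(-pa)$ and summing over $a$ modulo $d$ gives $L(1,\chi\psi)=0$, contrary to Dirichlet's theorem.
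\end{proof}

Let $\theta\in\R/\Z$ and $\varepsilon_j\in\{\pm1\}$, for $j\in\Z$, be independent and uniformly distributed. Put $S\coloneqq\sum_{j\neq0}\varepsilon_j/j$.

\begin{lemma}\label{lem:equi}
Let $k$ be uniform in $\{0,\ldots,p-1\}$. As $p\to\infty$, the triple $(k/p,(\chi(k+j))_j,S_k)$ converges in distribution to $(\theta,(\varepsilon_j)_j,S)$ in the space $\R/\Z\times\{0,\pm1\}^{\Z}\times\R$. Each moment of $S_k$ converges to that of $S$.
\end{lemma}

\begin{proof}
For integers $a,j_1,\ldots,j_n$ of absolute value less than $p/2$, Weil's bound \cite{Weil} gives
\[
\E\,e(ak/p)\prod_{i=1}^n\chi(k+j_i)=\E\,e(a\theta)\prod_{i=1}^n\varepsilon_{j_i}+O(n/\sqrt p).
\]
This proves the convergence of the first two coordinates. Grouping terms modulo $p$, we have
\[
S_k=\sum_{0<|j|<p/2}\chi(k+j)\omega_j,\qquad \omega_j=\frac\pi p\cot\frac{\pi j}p.
\]
Here $|\omega_j|\leq1/|j|$, and $\omega_j\to1/j$ as $p\to\infty$. For fixed $r\geq0$ and fixed even $n$, expanding the power and using Khintchine's inequality gives
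\[
\E\Big(\sum_{r<|j|<p/2}\chi(k+j)\omega_j\Big)^n\ll_n(r+1)^{-n/2}+\frac{(\log p)^n}{\sqrt p}.
\]
Large $r$ gives the joint convergence, and $r=0$ gives the uniform integrability of every power of $S_k$.
\end{proof}

The roots with $k=0$ are negligible. Indeed, $F(e(x/p))$ is bounded by $pe^{2\pi|x|}$, and vanishes at $x=0$ to order $1$ or $2$ with a leading coefficient of modulus at least $p^{-2}$. So for $R\geq1$, Jensen's formula gives
\begin{equation}\label{eq:kzero}
\sum_{\substack{f(\alpha)=0\\k=0,\ |x|<R}}\log\frac R{|x|}\leq3\log p+2\pi R.
\end{equation}

\begin{definition}
A root of $f$ is \emph{exceptional} if $|x|<1/16$, or if $k=0$ and $|x|\leq1/4$. Otherwise it is \emph{ordinary}.
\end{definition}

\begin{lemma}\label{lem:roots}\hfill
\begin{itemize}
\item[(i)] Every ordinary root satisfies $|u^2+u+3|\leq3.6$ and $1+|u|\leq4$.
\item[(ii)] Every exceptional root satisfies $1+|u|\leq1/|x|$.
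\item[(iii)] The sum of $\log(1/|x|)$ over the exceptional roots is at most $10^{-408}p$. In particular, there are at most $10^{-408}p$ of them.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that for $k\neq0$, the function $G_k$ has at most one zero in $|x|\leq1/4$. Two such zeros $x,x'$, or a double zero $x=x'$, would satisfy $\sum_j\chi(k+j)/((x-j)(x'-j))=0$. But the term $j=0$ has modulus at least $16$, while the others contribute at most $2\sum_{j\geq1}(j-1/4)^{-2}<6$. Since the zeros of $G_k$ are symmetric about the real axis, a zero in this disc is real.

Next put $z=u+1/2=-\frac i2\cot\pi x$, so that $u^2+u+3=z^2+11/4$. If $x=a+ib$, then
\[
|\cot\pi x|^2=1+\frac{\cos2\pi a}{\sin^2\pi a+\sinh^2\pi b}.
\]
The fraction is at most $0$ for $1/4\leq|a|\leq1/2$, and its denominator is at least $8|x|^2$ for $|a|\leq1/4$. Hence
\begin{equation}\label{eq:z}
|z|^2\leq\frac14+\frac1{32|x|^2}.
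\end{equation}

(i) If $|x|>1/4$, then $|z|^2\leq3/4$ by \eqref{eq:z}. Otherwise $x$ is real and $|x|\geq1/16$, so $z$ is purely imaginary and $|z|^2\leq\frac14\cot^2(\pi/16)<6.32$. In both cases the two bounds follow.

(ii) By \eqref{eq:z}, we have $1+|u|\leq2+1/(5|x|)\leq1/|x|$, since $|x|\leq1/4$.

(iii) By \eqref{eq:kzero}, the roots with $k=0$ contribute $O(\log p)$. Each $k\neq0$ carries at most one exceptional root. For this root, \eqref{eq:G} gives
\[
\Big|\frac{\chi(k)}x-S_k\Big|\leq\frac1{15}\cdot\frac{\pi^2}3<0.22,
\]
so $|S_k|>15.5$ and $\log(1/|x|)\leq|S_k|$. Put $\lambda=400$ and $n=15.5\lambda=6200$. By Lemma~\ref{lem:equi}, the sum in question is at most
\[
15.5^{1-n}\sum_kS_k^n+O(\log p)=\big(15.5^{1-n}\,\E S^n+o(1)\big)p.
\]
We have $\log\cosh s\leq s-1/2$ for $s\geq1$, and $\log\cosh s\leq s^2/2$ for all $s$. Therefore
\[
\log\E e^{\lambda S}=2\sum_{j\geq1}\log\cosh\frac\lambda j\leq2\lambda\sum_{j\leq\lambda}\frac1j<800\cdot6.57=5256.
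\]
Since $s^n\leq15.5^ne^{-n}e^{\lambda|s|}$ for real $s$, we conclude that $15.5^{1-n}\,\E S^n\leq31e^{-944}<4\cdot10^{-409}$.
\end{proof}

The last lemma of this section will show that our auxiliary polynomial rarely vanishes.

\begin{lemma}\label{lem:curve}
Fix a nonzero $P\in\Z[X,Y]$ and a real number $R\geq1$. Then the number of ordinary roots of $f$ with $|\Im x|\leq R$ and $P(\alpha,u)=0$ is $o(p)$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the compact set defined by $|\Re x|\leq1/2$, $|\Im x|\leq R$ and $|x|\geq1/16$. To a point $(\vartheta,(a_j)_j,s)$ of the space in Lemma~\ref{lem:equi}, attach the function
\[
G(x)=\frac{a_0}x-s-\sum_{j\neq0}\frac{a_jx}{j(j-x)}.
\]
Its value depends continuously on the point and on $x\in\Omega$. For $\eta\geq0$, let $E_\eta$ be the set of points for which some $x\in\Omega$ satisfies
\[
G(x)=0\qquad\text{and}\qquad\Big|P\Big(e(\vartheta),\frac1{e(x)-1}\Big)\Big|\leq\eta.
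\]
By compactness of $\Omega$, each $E_\eta$ is closed and $\bigcap_{\eta>0}E_\eta=E_0$.

The set $E_0$ has probability zero for $(\theta,(\varepsilon_j)_j,S)$. To see this, condition on $\theta$. For all but finitely many values of $\theta$, the second condition with $\eta=0$ leaves only finitely many $x\in\Omega$. For each of these, $G(x)=\sum_j\varepsilon_j/(x-j)$ has no atoms, by the Littlewood--Offord inequality.

A root counted in the lemma has $x\in\Omega$ and $\alpha=e(k/p)+O_R(1/p)$. So for fixed $\eta>0$ and large $p$, the triple $(k/p,(\chi(k+j))_j,S_k)$ lies in $E_\eta$. Applying Lemma~\ref{lem:equi} and then letting $\eta\to0$, we see that only $o(p)$ values of $k$ occur.

It remains to bound the number of roots for each $k$. For $k=0$ there are $O_R(\log p)$, by \eqref{eq:kzero}. For $k\neq0$, the entire function $F(e((k+x)/p))/F(\zeta^k)$ equals $1$ at $x=0$. By \eqref{eq:G} and \eqref{eq:interp}, it is $O_R(1+|S_k|)$ for $|x|\leq2R+2$. By Jensen's formula, it has $O_R(1+|S_k|)$ zeros in $\Omega$. Since $\sum_kS_k^2\ll p$, the Cauchy--Schwarz inequality finishes the proof.
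\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We now use the prime $2$. Borwein, Dobrowolski and Mossinghoff \cite{BDM} combined auxiliary polynomials with the congruence satisfied by a polynomial with odd coefficients. We do the same in two variables, and construct the auxiliary polynomial by the pigeonhole principle, in the spirit of Fekete's theorem \cite{Fekete} on sets of small capacity. What makes the construction work is that the constant $3.6$ in Lemma~\ref{lem:roots}(i) is less than $4$.

Put $K=1000$, $J=2K$, $D=J(J+1)$ and $\rho=3.6$.

\begin{lemma}\label{lem:aux}
There is a nonzero $P\in\Z[X,Y]$, independent of $p$, such that for every root $\alpha$ of $f$,
\begin{itemize}
\item[(i)] $2^{-J}(\alpha^p-1)^JP(\alpha,u)$ is an algebraic integer, and
\item[(ii)] $2^{-J}|P(\alpha,u)|\leq e^{-29}\max(1,|\alpha|)^D\,(1+|u|)\max\big(1,|u^2+u+3|/\rho\big)^K$.
\end{itemize}
\end{lemma}

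\begin{proof}
Put $A=2^{K+1}\rho^{K/2}$, and consider the polynomials
\begin{equation}\label{eq:P}
P=\sum_{i=0}^{D-1}\sum_{l=0}^{K-1}(a_{il}+b_{il}Y)\,X^i\,(Y^2+Y+3)^l
\end{equation}
with integers $0\leq a_{il},b_{il}\leq A\rho^{-l}$. Distinct coefficients give distinct polynomials, so their number exceeds
\[
\prod_{l=0}^{K-1}(A\rho^{-l})^{2D}>2^{(K+1)JD}.
\]
Let $L=(X-1)Y-1$. Since $\deg_YP<J$, there is a unique expansion
\[
(X-1)^JP=\sum_{j=0}^{J-1}P_j(X)L^j,\qquad P_j\in\Z[X],\quad\deg P_j<D+J.
\]
The number of possibilities for the residues $(P_j\bmod2^{J-j})_{0\leq j<J}$ is at most
\[
2^{(D+J)J(J+1)/2}=2^{(K+1)JD}.
\]
So two of our polynomials have the same residues. Their difference is a nonzero $P$ of the form \eqref{eq:P}, with $|a_{il}|,|b_{il}|\leq A\rho^{-l}$ and with $2^{J-j}\mid P_j$ for all $j$.

(i) Let $N(X)$ be the sum of the $X^a$ with $0<a<p$ and $\chi(a)=-1$. Then $\Phi_p=1+F+2N$, so $\Phi_p(\alpha)=1+2N(\alpha)$ and $L(\alpha,u)=-2N(\alpha)/\Phi_p(\alpha)$. Therefore
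\[
(\alpha^p-1)^JP(\alpha,u)=\sum_{j=0}^{J-1}P_j(\alpha)\,(-2N(\alpha))^j\,\Phi_p(\alpha)^{J-j}\in2^J\Z[\alpha].
\]

(ii) Apply the triangle inequality to \eqref{eq:P}, and use $2^{-J}DKA=2DK\cdot0.9^{500}<e^{-29}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $f=gh$ as in Lemma~\ref{lem:padic}. The last assertion of the theorem follows from Lemma~\ref{lem:cyclotomic}, Kronecker's theorem and Lemma~\ref{lem:small}. It remains to prove \eqref{eq:main}. Put $\delta=10^{-408}$.

Every root satisfies $\max(1,|\alpha|)^p\leq|\alpha^p-1|\,(1+|u|)$. Taking the product over the roots of $h$ and using Lemmas~\ref{lem:padic} and~\ref{lem:roots}, we get
\begin{equation}\label{eq:height}
p\log M(h)\leq(2\sqrt p+4)\log p+(\log4)\deg h+\delta p.
\end{equation}
In particular, $\log M(h)\leq2$.

Let $P$ be as in Lemma~\ref{lem:aux}. The vanishing of $P(\alpha,u)$ is invariant under Galois conjugation. So $h=h_0h_1$ with $h_0,h_1\in\Z[X]$ monic, where $P(\alpha,u)$ vanishes at every root of $h_0$ and at no root of $h_1$.

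We first bound $\deg h_0$. Since $h(0)=\pm1$, we have
\[
\frac{2\pi}p\sum_{h(\alpha)=0}|\Im x|=\sum_{h(\alpha)=0}\big|\log|\alpha|\big|=2\log M(h)\leq4.
\]
Thus at most $p/R$ roots of $h$ have $|\Im x|>R$. Take $R=1/\delta$. Lemmas~\ref{lem:roots}(iii) and~\ref{lem:curve} then give
\[
\deg h_0\leq2\delta p+o(p).
\]

Next we bound $\deg h_1$. By Lemma~\ref{lem:aux}(ii) and Lemma~\ref{lem:roots}(i), an ordinary root satisfies
\[
2^{-J}|P(\alpha,u)|\leq e^{-27}\max(1,|\alpha|)^D.
\]
We always have $|u^2+u+3|\leq\rho(1+|u|)^2$. So by Lemma~\ref{lem:roots}(ii), an exceptional root satisfies the same bound with an extra factor $|x|^{-2001}$. By Lemma~\ref{lem:aux}(i), the product of $2^{-J}(\alpha^p-1)^JP(\alpha,u)$ over the roots of $h_1$ is a nonzero integer. Moreover, the product of $\alpha^p-1$ over these roots divides the integer in Lemma~\ref{lem:padic}. Taking logarithms and using Lemma~\ref{lem:roots}(iii), we obtain
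\[
0\leq J(2\sqrt p+4)\log p+D\log M(h)-27\deg h_1+2001\,\delta p.
\]
Hence $\deg h_1\leq75\,\delta p$ for large $p$.

Altogether $\deg h\leq78\,\delta p<10^{-406}p$. Substituting this in \eqref{eq:height} gives $\log M(h)<2\cdot10^{-406}$, which proves \eqref{eq:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHKP} L.~Bary-Soroker, D.~Hokken, G.~Kozma, and B.~Poonen, \emph{Irreducibility of Littlewood polynomials of special degrees}, preprint, 2023.

\bibitem{BKK} L.~Bary-Soroker, D.~Koukoulopoulos, and G.~Kozma, \emph{Irreducibility of random polynomials: general measures}, Invent. Math. \textbf{233} (2023).

\bibitem{BDM} P.~Borwein, E.~Dobrowolski, and M.~J. Mossinghoff, \emph{Lehmer's problem for polynomials with odd coefficients}, Ann. of Math. \textbf{166} (2007), 347--366.

\bibitem{BV} E.~Breuillard and P.~P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. \textbf{223} (2019), 195--249.

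\bibitem{CGPS} B.~Conrey, A.~Granville, B.~Poonen, and K.~Soundararajan, \emph{Zeros of Fekete polynomials}, Ann. Inst. Fourier \textbf{50} (2000), 865--889.

\bibitem{Dob} E.~Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem{Fekete} M.~Fekete, \emph{\"Uber die Verteilung der Wurzeln bei gewissen algebraischen Gleichungen mit ganzzahligen Koeffizienten}, Math. Z. \textbf{17} (1923), 228--249.

\bibitem{IR} K.~Ireland and M.~Rosen, \emph{A classical introduction to modern number theory}, 2nd ed., Springer, 1990.

\bibitem{KLM} O.~Klurman, Y.~Lamzouri, and M.~Munsch, \emph{$L_q$ norms and Mahler measure of Fekete polynomials}, preprint, 2023.

\bibitem{KM} O.~Klurman and V.~Matei, \emph{Irreducibility of polynomials with random multiplicative coefficients revisited}, arXiv:2511.10359.

\bibitem{Kogler} C.~Kogler, \emph{The Odlyzko--Poonen conjecture on irreducibility of random polynomials}, arXiv:2609.26771.

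\bibitem{Lehmer} D.~H. Lehmer, \emph{Factorization of certain cyclotomic functions}, Ann. of Math. \textbf{34} (1933), 461--479.

\bibitem{Ljunggren} W.~Ljunggren, \emph{On the irreducibility of certain trinomials and quadrinomials}, Math. Scand. \textbf{8} (1960), 65--70.

\bibitem{MNT} J.~Min\'a\v{c}, T.~T. Nguyen, and N.~D. T\^an, \emph{Fekete polynomials, quadratic residues, and arithmetic}, arXiv:2111.05256.

\bibitem{Mossinghoff} M.~J. Mossinghoff, \emph{Mahler's problem and Turyn polynomials}, arXiv:2405.08281.

\bibitem{VX} P.~P. Varj\'u and M.~W. Xu, \emph{A random polynomial with multiplicative coefficients is almost surely irreducible}, arXiv:2511.04240.

\bibitem{Weil} A.~Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 204--207.

\end{thebibliography}

\end{document}
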